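\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\allowdisplaybreaks
\newcommand\bR{\mathbb{R}}
\newcommand\bC{\mathbb{C}}
\newcommand\bT{\mathbb{T}}
\newcommand\bS{\mathbb{S}}
\newcommand\bE{\mathbb{E}}
\newcommand\bP{\mathbb{P}}
\newcommand\cE{\mathcal{E}}
\newcommand\cR{\mathcal{R}}
\newcommand\cS{\mathcal{S}}
\newcommand\sM{\mathsf{M}}
\newcommand\Lip{\mathrm{Lip}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\begin{document}

\title[Stochastic stability of the Sinai billiard flow]{Stochastic stability of the Sinai billiard flow: a uniform spectral gap for the kinetic Fokker-Planck equation with specular reflection}
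\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the kinetic Fokker-Planck operator with angular diffusion of intensity $\nu$ and specular reflection in a planar Sinai billiard with finite horizon has a spectral gap that does not close as $\nu\to0$. The dissipation time and the total variation mixing time are of exact order $\log(1/\nu)$, and correlations decay exponentially, uniformly in $\nu$. As far as we know, stochastic stability of exponential mixing was previously available for the collision map but not for the billiard \textbf{flow}.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $z=(x,\theta)$, where $x\in\bT^2=\bR^2/\mathbb Z^2$ is a position and $\theta\in\bS^1$ determines the velocity $v=(\cos\theta,\sin\theta)$. Let $\Omega\subset\bT^2$ be the complement of finitely many disjoint strictly convex scatterers, and let $n_x$ be the unit normal at $x\in\partial\Omega$ pointing into $\Omega$. The phase space and the grazing set are
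$$
\Sigma=\Omega\times\bS^1,\qquad \gamma_0=\{(x,\theta):x\in\partial\Omega,\ v\cdot n_x=0\}.
$$
We consider the kinetic Fokker-Planck equation with specular reflection,
\begin{equation}\label{kfp}
\begin{aligned}
&\partial_tf=v\cdot\nabla_xf+\nu\,\partial_\theta^2f\quad\text{in }\Sigma,\\
&f(t,x,v)=f\big(t,x,v-2(v\cdot n_x)n_x\big),\quad x\in\partial\Omega .
\end{aligned}
\end{equation}
The term $\nu\partial_\theta^2$ models pitch-angle scattering in a weakly collisional plasma. The associated process is the kinetic Brownian motion (see \cite{ABT}), reflected at the scatterers. For $\nu=0$ it is the Sinai billiard flow, or the periodic Lorentz gas. Our aim is to show that the rate of convergence to equilibrium stays bounded away from zero as $\nu\to0$.

The ergodicity of the billiard is due to Sinai \cite{S}. Under the finite horizon condition, exponential mixing was proved by Young \cite{Y} for the collision map and by Baladi, Demers, and Liverani \cite{BDL} for the flow. See \cite{DL} for a survey and \cite{CCL} for the collision map in dimension three. Demers and Zhang \cite{DZh} showed that the spectral gap of the collision map survives a large class of random perturbations. A result on the map gives no control in the direction of the flow. Moreover, \cite{BDL} provides a gap for the generator and not for the time-one operator, so the perturbation theory used in \cite{DZh} does not directly apply to it.

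For flows without singularities, the effect of a weak diffusion has been studied since \cite{CKRZ} under the name of enhanced dissipation. If a Lipschitz flow mixes exponentially and the diffusion is elliptic, the dissipation time is $O(\log^2\nu)$, see \cite{FI}, \cite{CDE}. The optimal order $\log(1/\nu)$ has been established for several classes of random or time-periodic flows, see \cite{BBP}, \cite{ELM}, \cite{ACF}.

The works closest to ours concern smooth Anosov flows on closed manifolds. For an elliptic diffusion, Dyatlov and Zworski \cite{DZw} proved that the eigenvalues converge to the Pollicott-Ruelle resonances and that the gap is uniform for contact flows. Tao and Zworski \cite{TZ} deduced the bound $N\nu^{-K}e^{-\beta t}$ for the semigroup and asked whether it holds for the kinetic Brownian motion. For that process, Drouot \cite{D} had proved the convergence of the eigenvalues on compact sets. These arguments are microlocal and need a smooth flow. The billiard flow is not Lipschitz, since its derivative blows up along every orbit that touches $\gamma_0$.

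Informally, we prove the following (see Theorems \ref{thm1} and \ref{thm2}). The estimate of Tao and Zworski holds for \eqref{kfp} in every planar Sinai billiard with finite horizon and in every $L_p$, $1\le p\le\infty$. In addition, the correlation functions converge to those of the billiard flow, uniformly in time and with an exponential weight. No genericity condition is imposed on the table. To our knowledge, this is the first spectral gap for a noisy billiard flow that is uniform in the noise.

\section{Notation and conventions}

\begin{itemize}
\item Geometric notation. We identify $\bR^2$ with $\bC$, so that $v=e^{i\theta}$, and we lift scatterers and trajectories to the plane when convenient. By $d_O$ we denote the signed distance to a scatterer $O$. It is convex and negative inside $O$. We set $d=\min_Od_O$ and $n_x=\nabla d(x)$. We fix $d_0\in(0,1)$ such that $d_O$ is $C^2$ on $\{|d_O|\le d_0\}$ and distinct lifted scatterers are at least $4d_0$ apart. For $\rho\le d_0$,
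$$
\cS_\rho=\{(x,\theta):0\le d(x)\le\rho,\ |v\cdot n_x|\le\rho\}.
$$

\item Function spaces. Let $\mu$ be the normalized Lebesgue measure on $\Sigma$, and let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ be the inner product and the norm of $L_2(\mu)$. We set $\Pi g=\int g\,d\mu$. Functions on $\Sigma$ are real valued and are extended by zero to $\bT^2\times\bS^1$. The norm $\|\cdot\|_{\Lip}$ includes the supremum norm. The velocity reversal $(x,\theta)\mapsto(x,\theta+\pi)$ and the composition with it are both denoted by $\iota$.

\item Motions in the frame of the particle. For $p,\zeta\in\bC$ and $\alpha\in\bR$,
$$
T_pg(x,\theta)=g(x+e^{i\theta}p,\theta),\quad R_\alpha g(x,\theta)=g(x,\theta+\alpha),\quad R^\zeta_\alpha=T_\zeta R_\alpha T_{-\zeta}.
$$
Thus $R_\alpha T_p=T_{e^{i\alpha}p}R_\alpha$, and $R^\zeta_\alpha$ rotates the particle about the point $x+e^{i\theta}\zeta$.

\item Mollifiers. Fix an even probability density $\varphi\in C_0^\infty(-1,1)$ and set
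\begin{align*}
&M_r=\iint T_{r^2s_1+irs_2}\,\varphi(s_1)\varphi(s_2)\,ds_1ds_2,\qquad B_\alpha=\int R_{\alpha s}\,\varphi(s)\,ds,\\
&B^\zeta_\alpha=T_\zeta B_\alpha T_{-\zeta},\qquad \sM_r=M_rB_rM_r .
\end{align*}
These are self-adjoint contractions of $L_2(\bT^2\times\bS^1)$, and
\begin{equation}\label{smooth}
\|\sM_rg\|_{\Lip}\le Nr^{-4}\|g\|.
\end{equation}

\item By $P^0_t$ we denote the semigroup of $v\cdot\nabla_x+\nu\partial_\theta^2$ on $\bT^2\times\bS^1$, without scatterers.

\item Small parameters. We put
$$
L=\log(1/\nu),\qquad \eta=\nu^{1/2}L^2 .
$$
The geometric arguments take place at times not exceeding $AL$, where $A$ is a fixed large number. A continuous real path $w$ is \textit{small} if its oscillation on $[0,2AL]$ is at most $\eta$. A Brownian motion with variance $2\nu t$ is small with probability at least $1-\nu^{10}$.

\item Conventions. Constants $N$ and constants in $O(\cdot)$ depend on $\Omega$ and $A$ and may vary between occurrences. The numbers $c_0$, $b$, $A_0$, $m$, $\lambda$ introduced below depend only on $\Omega$. We always take $\nu$ sufficiently small in terms of $\Omega$, $A$, and the exponent $\varepsilon$ that appears below.
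\end{itemize}

\section{Main results}

\begin{assumption}\label{ass}
The scatterers have $C^3$ boundaries of positive curvature and pairwise disjoint closures. The horizon is finite: every straight line meets the interior of a scatterer.
\end{assumption}

By compactness, there is $\tau_+$ such that every $C^1$ curve of length $\tau_+$ whose direction oscillates by at most $\eta$ meets the interior of a scatterer.

\begin{definition}[trajectories]
Let $w$ be a continuous path with $w(0)=0$, and let
$$
c(t)=\int_0^te^{iw(s)}\,ds .
$$
A \textit{frame} is an isometry of $\bC$. The trajectory driven by $w$ from a frame $u_0$ with $u_0(0)\in\Omega$ is
$$
x(t)=u_k(c(t)),\qquad t_k\le t\le t_{k+1}.
$$
Here $t_0=0$, $t_k$ is the time of the $k$-th collision, and $u_k$ is $u_{k-1}$ followed by the reflection in the tangent line to $\partial\Omega$ at $x_k=x(t_k)$. The trajectory stops if a collision is tangential or if collisions accumulate. For $z=(x,\theta)$ we take $u_0(\zeta)=x+e^{i\theta}\zeta$ and write $\Phi^w_tz=(x(t),\arg\dot x(t))$.
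\end{definition}

The billiard flow is $\Phi_t=\Phi^0_t$. If $w$ is a Brownian motion with variance $2\nu t$, we set
$$
Z_t=\Phi_t^wz,\qquad P_tg(z)=\bE_zg(Z_t).
$$
Between collisions $d\theta=\pm dw$, and the sign changes at each collision. The integral of an adapted sign against $w$ is again a Brownian motion. Hence $Z$ is the reflected kinetic Brownian motion. By It\^o's formula, every classical solution of \eqref{kfp} equals $P_tf(0,\cdot)$, and we take $P_t$ as the solution operator in general. The following facts are proved in Appendix \ref{appA}.

\begin{lemma}\label{basic}
$(i)$ For every $w$, the map $\Phi_t^w$ is defined almost everywhere. It is one-to-one and preserves $\mu$ on the set of points having an even number of collisions, and likewise for an odd number. In particular, $\|g\circ\Phi^w_t\|\le\sqrt2\|g\|$.

$(ii)$ The measure $\mu$ is invariant for the strong Markov process $Z$. Under $\bP_\mu$, the processes $(Z_s)_{s\le t}$ and $(\iota Z_{t-s})_{s\le t}$ have the same law, so $P_t^*=\iota P_t\iota$. Also, $P_tg=P_t^0g$ on $\{d>t\}$.

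$(iii)$ We have $2\nu\int_0^\infty\|\partial_\theta P_tg\|^2\,dt\le\|g\|^2$.
\end{lemma}

We now state the main results.

\begin{theorem}[uniform spectral gap]\label{thm1}
Under Assumption \ref{ass}, there are $\nu_0,\beta,b,A_*>0$ depending only on $\Omega$ such that, for $0<\nu\le\nu_0$ and $1\le p\le\infty$, the following assertions hold.

$(i)$ $\|P_t-\Pi\|_{L_p\to L_p}\le e^{-\beta t}$ for $t\ge A_*\log(1/\nu)$. Consequently,
$$
\|P_t-\Pi\|_{L_p\to L_p}\le2\nu^{-A_*\beta}e^{-\beta t},\qquad t\ge0,
$$
and the spectrum of the generator on mean zero functions in $L_2$ lies in $\{\Re\le-\beta\}$.

$(ii)$ $\|P_t-\Pi\|_{L_p\to L_p}\ge1/2$ for $t\le b\log(1/\nu)$.
\end{theorem}

\begin{theorem}[stability of correlations]\label{thm2}
Under Assumption \ref{ass}, for every $\varsigma\in(0,1]$ there are $N,\gamma,\delta>0$ such that, for $0<\nu\le\nu_0$, $t\ge0$, and all $\varsigma$-H\"older functions $f,g$ on $\Sigma$,
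\begin{align}
|\langle f,P_tg\rangle-\langle f,g\circ\Phi_t\rangle|&\le N\nu^\delta e^{-\gamma t}\|f\|_{C^\varsigma}\|g\|_{C^\varsigma},\label{stab}\\
|\langle f,P_tg\rangle-\Pi f\,\Pi g|&\le Ne^{-\gamma t}\|f\|_{C^\varsigma}\|g\|_{C^\varsigma}.\label{unif}
\end{align}
\end{theorem}

The Green-Kubo diffusion matrix of the particle in the plane is $D^{ij}_\nu=\frac12\int_0^\infty(\langle v_i,P_tv_j\rangle+\langle v_j,P_tv_i\rangle)\,dt$. Integrating \eqref{stab} in $t$ gives the following.

\begin{corollary}
The diffusion matrix $D_\nu$ converges to that of the deterministic Lorentz gas, and $|D_\nu-D_0|\le N\nu^\delta$.
\end{corollary}

\begin{remark}
The case $p=\infty$ of Theorem \ref{thm1} is the total variation estimate, uniformly over almost every starting point. It fails if the table has a free corridor. Indeed, a particle that starts in the middle of the corridor, within an angle $\nu^{1/3}$ of its direction, has no collision and keeps a small angle for a time of order $\nu^{-1/3}$ with probability close to one. We do not claim that $\beta$ is optimal, and we do not identify the limit of the gap.
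\end{remark}

The only statistical property of the billiard that we use is the following.

\begin{theorem}[{\cite[Corollary 1.3]{BDL}}]\label{bdl}
Under Assumption \ref{ass}, there are $\upsilon,N>0$ such that, for Lipschitz $f,g$ on $\Sigma$ and $t\ge0$,
$$
|\langle f,g\circ\Phi_t\rangle-\Pi f\,\Pi g|\le Ne^{-\upsilon t}\|f\|_{\Lip}\|g\|_{\Lip}.
$$
\end{theorem}

Theorems \ref{thm1} and \ref{thm2} rest on two propositions.

\begin{proposition}[non-concentration near the grazing set]\label{nonconc}
There are $A_0,\rho_0>0$ such that, for $\nu^{1/10}\le\rho\le\rho_0$ and almost every $z$,
$$
\bP_z\big(Z_t\in\cS_\rho\text{ for some }t\in[A_0L,AL]\big)\le NL^3\rho .
$$
\end{proposition}

A trajectory is \textit{$\rho$-regular} on $[0,t]$ if $d(x(0))>\rho^2$ and it does not meet $\cS_\rho$ on $[0,t]$. We set
\begin{equation}\label{err}
\cE(g,t)=\rho\|g\|+e^{-\lambda t}\|\partial_\theta g\|+\Big(\bE_\mu\big[g(Z_t)^2;\ Z\text{ is not $2\rho$-regular on }[0,t]\big]\Big)^{1/2}.
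\end{equation}

\begin{proposition}[insertion of a mollifier]\label{key}
There are $m\ge20$ and $\lambda>0$ with the following property. Let $\rho=\nu^\varepsilon$ with $0<\varepsilon\le1/(3m)$, and let $m\log(1/\rho)\le t',t\le AL$. Then
$$
\big|\langle P^*_{t'}f,(1-\sM_{\rho^m})P_tg\rangle\big|\le NL\big(\cE(\iota f,t')\|g\|+\|f\|\,\cE(g,t)\big).
$$
\end{proposition}

\section{Method of the proof and organization of the paper}

\subsection{Unfolding the noise}
If two nearby particles receive the same angular noise and are reflected at slightly different times, the resulting random map is not differentiable. We therefore reflect the noise together with the particle. A trajectory is then a folded copy of one fixed $C^1$ curve $c$. This is a pathwise form of the mirror extension used for kinetic equations with specular reflection in \cite{GHJO}, \cite{DGY}, written with frames as in the stochastic development of \cite{ABT}, \cite{D}. The linearized motion becomes a sum of infinitesimal rotations about the collision points, with \textit{positive} coefficients. This gives hyperbolicity and distortion bounds for every small path, with no regularity of $w$ beyond continuity.

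\subsection{The two main difficulties}
\textit{Issue 1: slow modes near the singularities.} It is not enough to discard a set of orbits of small measure, because a slowly decaying mode could live on that set. Proposition \ref{nonconc} excludes this. The noise spreads the particle over a curve of length about $\nu^{1/2}$, and we prove a growth lemma for that curve with $w$ frozen. We follow the method of homogeneity strips and one-step expansion, see \cite{BSC} and \cite[Chapter 5]{CM}, and track sums of inverse expansions as in \cite{DZh}.

\textit{Issue 2: the direction of the flow.} In this direction the noise smooths only at scale $\nu$, and the dynamics does not expand. For a frozen path, $g\circ\Phi_t^w$ is almost constant along curves that are close to arcs of rotation about a point ahead of the particle. The function evolved backward has the same property with a point behind the particle. Averaging over both families of arcs suppresses oscillations in all three directions (Lemma \ref{rot}). This is a form of the cancellation mechanism of Dolgopyat \cite{Do} and Liverani \cite{L}. We apply it one dyadic scale at a time, so no regularity of invariant foliations is needed.

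\textit{The scheme.} Proposition \ref{key} replaces arbitrary $L_2$ data by data that are smooth at a scale $\nu^{m\varepsilon}$, with $\varepsilon$ as small as we like. For such data, Theorem \ref{bdl} gives a gain before the noise has had time to act.

\subsection{Organization of the paper}
Section \ref{sec5} treats the geometry of trajectories and proves Proposition \ref{nonconc}. Section \ref{sec6} proves Proposition \ref{key}, and Section \ref{sec7} proves the two theorems. The appendices contain the proof of Lemma \ref{basic} and two estimates for the motion without scatterers.

\section{Trajectories driven by a small path}\label{sec5}

Unless it is stated to be random, $w$ is a fixed small path in this section. Let $\kappa_k$ be the curvature at $x_k$. Let $\phi_k\in(-\pi/2,\pi/2)$ be the angle from $-n_{x_k}$ to the incoming velocity, measured after applying $u_{k-1}^{-1}$. We put
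$$
\varkappa_k=2\kappa_k/\cos\phi_k,\qquad\psi_k=\phi_k-w(t_k).
$$
If $\cos\phi_k\ge2\eta$, the next flight stays on the outer side of the tangent line at $x_k$. It ends on another scatterer, and $4d_0\le t_{k+1}-t_k\le\tau_+$.

\subsection{Linearization and comparison}

\begin{lemma}\label{lin}
Let $u_0=u_0(a)$ be a $C^1$ family of frames with $\partial_au_0(\zeta)=Du_0[i(\zeta-\zeta_0)]$. Assume that either

\quad (a) $\zeta_0=0$, and we set $t_0=0$, or

\quad (b) $\zeta_0(a)=-d_0/4+O(\eta)$, and we set $t_0=-d_0/4$ in the formulas below.

\noindent Suppose that $\cos\phi_k\ge2\eta$ for $k\le n$. For $1\le k\le n$ put $\zeta_k=c(t_k)$ and
$$
\ell_{jk}=\Re\big[(\zeta_k-\zeta_j)\overline{\dot c(t_k)}\big],\quad\omega_0=1,\quad\omega_k=\varkappa_k\sum_{j<k}\omega_j\ell_{jk},\quad J_k=\sum_{j\le k}\omega_j .
$$
Then the following assertions hold.

$(i)$ $\partial_au_k(\zeta)=Du_k\big[i\sum_{j\le k}\omega_j(\zeta-\zeta_j)\big]$.

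$(ii)$ All $\omega_k$ are positive. There is $c_0>0$ such that $J_k\ge(1+c_0/\cos\phi_k)J_{k-1}$ for $k\ge2$, and also for $k=1$ in case (b).

$(iii)$ $J_k/2\le\partial_a\psi_k\le J_k$, $|\partial_ax_k|=\omega_k/(2\kappa_k)$, and $|\partial_at_k|\le N\omega_k$. Moreover, $|\partial_au_k(c(t))|\le NJ_k$ when $|t-t_k|$ is bounded. In case (a), $|\partial_a\log t_1|\le N/\cos\phi_1$.

$(iv)$ If $\Delta$ denotes the difference between two values of $a$, then
$$
|\Delta\log J_n|\le Nn\eta+\sum_{k=1}^n\big(|\Delta\log\varkappa_k|+|\Delta\log(t_k-t_{k-1})|\big).
$$
\end{lemma}

\begin{proof}
Since $w$ is small,
\begin{equation}\label{ell}
(\zeta_k-\zeta_j)\overline{\dot c(t_k)}=(t_k-t_j)(1+O(\eta)).
\end{equation}
The collision times are $C^1$ in $a$ by the implicit function theorem, because $c\in C^1$. Suppose that $(i)$ holds for $k-1$. The vector $\partial_au_{k-1}(\zeta_k)$ has the component $\xi_k=\sum_{j<k}\omega_j\ell_{jk}>0$ across the trajectory and the component $O(\eta)\xi_k$ along it. Hence
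$$
|\partial_ax_k|=\xi_k/\cos\phi_k,\qquad|\partial_at_k|\le N\xi_k/\cos\phi_k ,
$$
and the tangent line at $x_k$ turns at the rate $\kappa_k\xi_k/\cos\phi_k$. The reflection in this line varies by an infinitesimal rotation about $x_k$ at twice that rate, which is $\omega_k$. Since the scatterer is convex, this rotation has the same sense as the earlier ones in the plane of $c$. This proves $(i)$.

In the plane of $c$, the normal turns at the rate $-J_{k-1}-\omega_k/2$, so $\partial_a\psi_k=J_{k-1}+\omega_k/2$. By \eqref{ell}, $\xi_k\ge J_{k-1}(t_k-t_{k-1})/2$, which gives $(ii)$. The geometric growth of $J_k$ gives $\sum_{j\le k}\omega_j(t_k-t_j)\le NJ_k$, and $(iii)$ follows.

Finally, $\omega_k$ is the sum, over the chains $0=j_0<\dots<j_l=k$, of the positive products $\prod_i\varkappa_{j_i}\ell_{j_{i-1}j_i}$. By \eqref{ell}, the logarithm of each product satisfies the bound in $(iv)$. Hence so does the logarithm of their sum $J_n$.
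\end{proof}

\begin{lemma}\label{comp}
There is $N_1=N_1(\Omega)$ with the following property. Consider two trajectories that start at $z$ and $z'$ and are driven by small paths, possibly different. Suppose that the first one avoids $\cS_\rho$ up to its $l$-th collision, that $\rho$ is small, and that
$$
\delta:=(|z-z'|+\eta)\prod_{k\le l}\frac{N_1}{\cos\phi_k}\le\rho^3 .
$$
Then the second one hits the same first $l$ scatterers. The corresponding collision times, points, and angles differ by at most $\delta$. The corresponding flights are $N\delta$-close in $C^1$.
\end{lemma}

\begin{proof}
The direction of a flight is constant up to $\eta$. Hence, if the starting times, points, and directions of two flights differ by at most $\delta'\in[\eta,\rho^3]$, the flights are $N\delta'$-close in $C^1$. Along the first one, $|\dot d|>\rho$ wherever $d\le\rho$. The set $\{d\le\rho\}$ therefore consists of a possibly empty initial part, where $\dot d>\rho$, and a final part, where $\dot d<-\rho$. The second flight cannot collide before the final part. There it crosses $\partial\Omega$ transversally, within $N\delta'/\cos\phi_k$ of $x_k$. The lemma follows by induction on $k$.
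\end{proof}

\begin{lemma}[short times]\label{short}
There is $b>0$ such that, for $t\le bL$,
$$
\|P_tg-g\circ\Phi_t\|\le N\nu^b\|g\|_{\Lip}.
$$
\end{lemma}

\begin{proof}
Let $n=\lceil t/d_0\rceil+2$. Consider Lemma \ref{lin} (a) with $w=0$ and $a=\theta$. We claim that
\begin{equation}\label{mom}
\int J_n\,d\mu\le N^n .
\end{equation}
Fix the starting point $x$ and the scatterers $O_1,\dots,O_n$ that are hit. There are at most $N^n$ choices of these scatterers. The point $x_n$ then determines $\theta$, by the classical variational characterization of billiard paths. Indeed, the length of the polygon $x,y_1,\dots,y_{n-1},x_n$ is a convex function on $\prod_{k<n}\overline{O_k}$. At the billiard path its gradient in $y_k$ is $-2\cos\phi_k\,n_{x_k}$. By the strict convexity of $O_k$, this path is the only minimizer. Since $|\partial_\theta x_n|\ge J_n/N$, the area formula gives \eqref{mom}.

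Let $\rho=\nu^{1/20}$. A billiard orbit that meets $\cS_\rho$ stays in $\cS_{N\rho}$ for a time $\rho$, and $\mu(\cS_{N\rho})\le N\rho^2$. Hence, outside a set of measure $N^n\rho$, the orbit avoids $\cS_\rho$ up to time $n\tau_+$, satisfies $d(x(t))>\rho$, and has $J_n\le1/\rho$. For such an orbit, Lemma \ref{lin} $(ii)$ gives $\prod_{k\le n}N_1/\cos\phi_k\le N^n\rho^{-2}$. The constants here do not depend on $A$. Choose $b\le1/80$ so that $N^n\le N\nu^{-1/40}$. Lemma \ref{comp} then gives $|\Phi_t^wz-\Phi_tz|\le N\rho^3$ for every small $w$. The exceptional set has measure at most $N\nu^{1/40}$, and the assertion follows.
\end{proof}

\subsection{A growth lemma}

\begin{lemma}\label{growth}
There are $A_0',\rho_0>0$ depending only on $\Omega$ with the following property. Let $u_0(a)$, $a\in I=[-\eta,\eta]$, be as in Lemma \ref{lin} (b), with $d(u_0(0))\ge d_0/2$. Let $\nu^{1/10}\le\rho\le\rho_0$. Then the set of $a\in I$ for which the trajectory stops before time $AL$, or meets $\cS_\rho$ during $[A_0'L,AL]$, has measure at most $NL(\nu^{3/5}+\rho\eta)$.
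\end{lemma}

\begin{proof}
Put $\rho_*=\nu^{3/10}$, so that $L\eta/\rho_*\to0$. We will choose a large integer $j_0$ and then a small $\delta_0>0$, both depending only on $\Omega$. The \textit{strips} are the central interval $\{\cos\psi\ge j_0^{-2}\}$ and the two components of $\{(j+1)^{-2}\le\cos\psi<j^{-2}\}$ for each $j\ge j_0$. For an interval $W\subset I$ we write $|W|_k=\int_WJ_k\,da$.

We construct families $\mathcal G_n$ of disjoint intervals, starting from $\mathcal G_0=\{I\}$. On each $W\in\mathcal G_n$ the first $n$ scatterers will be fixed, $\cos\phi_k\ge\rho_*/N$ and $\psi_k$ will lie in one strip for each $k\le n$, and $|W|_n\le\delta_0$.

\textbf{Step 1: distortion.} We claim that the oscillation of $\log J_n$ on such a $W$ is bounded. By Lemma \ref{lin} $(iii)$, $\log\kappa_k$ and $\log(t_k-t_{k-1})$ oscillate by at most $N|W|_k$. If $\psi_k$ lies in the $j$-th strip, then $|W|_k\le Nj^{-3}$. Therefore $\log\cos\psi_k$ oscillates by at most $Nj^2|W|_k\le N|W|_k^{1/3}$. The last bound also holds in the central strip, with $N$ depending on $j_0$. Replacing $\psi_k$ with $\phi_k$ costs $N\eta/\rho_*$. Since $|W|_k\le(1+c_0)^{k-n}\delta_0$ and $n\le NL$, the claim follows from Lemma \ref{lin} $(iv)$.

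\textbf{Step 2: one flight.} Let $W\in\mathcal G_n$. Ignoring the scatterers, extend each flight $u_n(c(t))$, $t\ge t_n$, to a length that exceeds $\tau_++1$ by the largest diameter of a scatterer. By Lemma \ref{lin} $(iii)$, all these curves lie within $N\delta_0$ of one ray. List the scatterers, other than the one just hit, that come within $N\delta_0$ of the initial segment of length $\tau_+$ of this ray. Their number is bounded independently of $j_0$ and $\delta_0$. They are convex and separated, so the ray passes near them in a definite order, which all the extended flights respect.

For a listed scatterer $O$, let $m_O(a)$ be the minimum of $d_O$ along the extended flight. It varies by at most $N\delta_0$ on $W$. We claim that, if $|m_O|\le\delta_0$ at some point of $W$, then
\begin{equation}\label{mono}
m_O\text{ is monotone on }W,\qquad|m_O'|\ge J_n/N\quad\text{a.e.}
\end{equation}
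Indeed, any minimizing time $t$ is interior and satisfies $t\ge t_n+d_0/4$. At that time $\nabla d_O$ is orthogonal to the velocity. By Lemma \ref{lin} $(i)$, the derivative of $d_O(u_n(c(t)))$ in $a$ is
$$
\pm\sum_{j\le n}\omega_j\Re\big[(c(t)-\zeta_j)\overline{\dot c(t)}\big],
$$
and the sum is at least $J_n/N$. The sign records the side of the ray on which $O$ lies. Both signs cannot occur, because $O$ would then lie in a strip of width $N\delta_0$. The one-sided derivatives of a minimum are attained at minimizers, so \eqref{mono} follows.

Suppose that the extended flight enters $O$ at an angle $\phi$. At the entry point, $O$ contains a tangent disk of a fixed radius and is contained in another. Hence
\begin{equation}\label{depth}
N^{-1}(\cos\phi-N\eta)_+^2\le-m_O\le N(\cos\phi+\eta)^2 .
\end{equation}

Discard the parameters for which $|m_O|\le\rho_*^2$ for some listed $O$. Among the remaining ones, those whose next collision is on $O$ form the set where $m_O<-\rho_*^2$ and $m_{O'}>\rho_*^2$ for all earlier $O'$. By \eqref{mono} this set is an interval, and by \eqref{depth} we have $\cos\phi_{n+1}\ge\rho_*/N$ on it. The function $\psi_{n+1}$ is monotone there, so each strip cuts out one subinterval. We call these subintervals the \textit{children} of $W$. A child $W'$ with $|W'|_{n+1}>\delta_0$ is divided into intervals of $|\cdot|_{n+1}$-length between $\delta_0/2$ and $\delta_0$. This defines $\mathcal G_{n+1}$.

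\textbf{Step 3: one-step expansion.} If $\delta_0\ll j_0^{-4}$, at most one child lies in the central strip. Indeed, if there is such a child on $O$, then \eqref{depth} gives $m_O\le-j_0^{-4}/N$ at some point. Then $m_O<-\rho_*^2$ on all of $W$, and no later scatterer has a child. Lemma \ref{lin} $(ii)$ now gives, for $j_0$ large,
$$
\sum_{\text{children }W'}\ \sup_{W'}\frac{J_n}{J_{n+1}}\le\frac1{1+c_0}+N\sum_{j\ge j_0}j^{-2}\le\vartheta<1 .
$$
Put $h(W)=\sup_W1/J_n$ and $S_n=\sum_{W\in\mathcal G_n}h(W)$. The undivided children contribute at most $\vartheta S_n$ to $S_{n+1}$. By Step 1, an interval $W''$ produced by a division satisfies $h(W'')\le N|W''|/\delta_0$, where $|W''|$ is its Lebesgue measure. Thus $S_{n+1}\le\vartheta S_n+N\eta$, and
\begin{equation}\label{Sn}
S_n\le\vartheta^n+N\eta .
\end{equation}

\textbf{Step 4: conclusion.} By \eqref{mono}, for $\delta\le\delta_0$ the parameters of generation $n$ with $|m_O|\le\delta$ for some listed $O$ have measure at most $N\delta S_n$. In particular, the parameters discarded up to time $AL$ have measure at most $NL\rho_*^2=NL\nu^{3/5}$.

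Suppose that a remaining trajectory meets $\cS_\rho$ near $O$ during the flight after the $n$-th collision. If $O$ is not the scatterer just hit, the convexity of $d_O$ gives $|m_O|\le N\rho$. If it is, convexity gives $\cos\phi_n\le\rho+N\eta$, and then \eqref{depth} gives $|m_O|\le N\rho$ in generation $n-1$. At times $t\ge A_0'L$ we have $n\ge A_0'L/\tau_+-1$. For $A_0'$ large, \eqref{Sn} gives $S_{n-1},S_n\le N\eta$. It remains to sum over the at most $NL$ generations.
\end{proof}

\subsection{Proof of Proposition \ref{nonconc}}
Now $w$ is Brownian. Let $\tau$ be the first time at which $d(x(t))\ge d_0$. We claim that, for almost every $z$,
\begin{equation}\label{exit}
\bP_z(\tau>N)\le N\nu .
\end{equation}
Before $\tau$, the function $V=(1+d)\,v\cdot n_x$ satisfies $|V|\le2$ and jumps upward at collisions. Its drift is
$$
(v\cdot n_x)^2+(1+d)D^2d(v,v)-\nu V\ge1/N,
$$
since the curvature is positive. Its martingale part has quadratic variation at most $8\nu t$. Chebyshev's inequality gives \eqref{exit}.

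By the strong Markov property, it remains to consider a starting point with $d\ge d_0$. There is no collision before time $s=d_0/2$. On $[0,s]$ write $w(t)=\bar w(t)+at/s$, where $a=w(s)$. The variable $a$ has a density bounded by $N\nu^{-1/2}$. It is independent of the bridge $\bar w$ and of the later increments. Fix $\bar w$ and the later increments, assuming that both are small, and let $|a|\le\eta$. These restrictions remove a probability of at most $\nu$.

Up to a fixed isometry, the frame of the particle at time $s$ is $\zeta\mapsto\int_0^se^{iw}\,dt+e^{ia}\zeta$. Its derivative in $a$ is the rotation at unit rate about
$$
\zeta_0=-e^{-ia}\int_0^s\frac ts\,e^{iw(t)}\,dt=-\frac{d_0}4+O(\eta).
$$
Lemma \ref{growth} applies. With $A_0=A_0'+1$, the probability in question is at most
$$
N\nu+N\nu^{-1/2}L(\nu^{3/5}+\rho\eta)\le NL^3\rho .\qquad\qed
$$

\section{Proof of Proposition \ref{key}}\label{sec6}

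Choose $m_0$ such that $N_1/s\le(1+c_0/s)^{m_0}$ for $0<s\le1$, where $N_1$ is the constant of Lemma \ref{comp}. We take $m\ge21m_0+32$, and we may increase it once more in Step 2. Put
$$
\sigma=\rho^{21m_0+22},\qquad\alpha_*=\rho^{m-8},\qquad\text{so that}\quad\eta\le\rho^m,\quad\alpha_*\le\rho^2\sigma .
$$
In Steps 1--3 we fix a small path $w$ and write $\Phi=\Phi^w_t$. Let $\cR_\rho$ be the open set of points whose trajectory is $\rho$-regular on $[0,t]$ and is not on $\partial\Omega$ at time $t$.

\textbf{Step 1: stable curves.}
Let $z\in\cR_{\rho/2}$ have the collision times $t_1<\dots<t_n$, and put $t_0=0$, $t_{n+1}=t$. Rotate the final frame about the endpoint $x(t)$, and run the motion backward with the same path. We apply Lemma \ref{lin} (a) to the reversed trajectory. It shows that the initial frame moves by a sum of rotations about the points $c(t_k)$, $1\le k\le n+1$, at the positive rates
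\begin{equation}\label{rates}
\omega^*_{n+1}=1,\qquad\omega_k^*=\varkappa_k\sum_{j>k}\omega_j^*\Re\big[(c(t_j)-c(t_k))\overline{\dot c(t_k)}\big].
\end{equation}
This sum is the rotation at the rate $J=\sum_k\omega_k^*$ about the center
$$
\zeta(z)=J^{-1}\sum_k\omega_k^*c(t_k).
$$
By Lemma \ref{lin} $(ii)$, $J\ge e^{\lambda t}/N$ with $\lambda=\tau_+^{-1}\log(1+c_0)$, and the weights $\omega_k^*$ decay geometrically in $k$. Consequently,
\begin{equation}\label{center}
t_1/2\le\Re\zeta(z)\le N,\qquad|\Im\zeta(z)|\le N\eta .
\end{equation}
Along the resulting curve of initial points, the angle $\theta$ increases at the rate $J$. We denote by $\Psi_\alpha z$ the point of this curve at which the angle has increased by $\alpha$.

We claim that, for $|\alpha|\le\alpha_*$,
\begin{equation}\label{slide}
\Psi_\alpha\cR_\rho\subset\cR_{\rho/2},\qquad\Psi_\alpha\cR_{2\rho}\subset\cR_\rho,\qquad J(\Psi_\alpha z)/J(z)=1+O(\rho)\ \text{ on }\cR_\rho .
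\end{equation}
Let $z\in\cR_\rho$. As long as the curve stays in $\cR_{\rho/2}$, Lemma \ref{lin} $(iii)$ applies. The collision times, points, and angles and the flights change by at most $N\alpha_*$, and $\log(t-t_n)$ changes by at most $N\alpha_*/\rho$. At each time, $d$ and, near the boundary, $|v\cdot n_x|$ therefore change by at most $N\alpha_*$. Here we use that $|v\cdot n_x|$ is unchanged by a reflection. So the curve stays in $\cR_{3\rho/4}$ and can be continued up to $|\alpha|=\alpha_*$. The second inclusion is proved in the same way. Lemma \ref{lin} $(iv)$ gives $|\Delta\log J|\le NL\alpha_*/\rho\le\rho$, which proves \eqref{slide}.

The map $\Psi_\alpha$ is one-to-one on $\cR_\rho$, with inverse $\Psi_{-\alpha}$. In the coordinates $\Phi z$, it keeps the position fixed and acts on the angle with the derivative $J(z)/J(\Psi_\alpha z)$. By Lemma \ref{basic} $(i)$ and Fubini's theorem,
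\begin{equation}\label{jac}
\Psi_\alpha\text{ has the Jacobian }1+O(\rho)\text{ on }\cR_\rho .
\end{equation}
The final angle moves by at most $Ne^{-\lambda t}$. Integrating $|\partial_\theta g|$ over an arc of that length gives
\begin{equation}\label{almost}
\|1_{\cR_\rho}(g\circ\Phi\circ\Psi_\alpha-g\circ\Phi)\|\le Ne^{-\lambda t}\|\partial_\theta g\| .
\end{equation}

\textbf{Step 2: the center is almost constant on small sets.}
We claim that, if $z,z'\in\cR_{\rho/2}$ and $|z-z'|\le N\sigma$, then
\begin{equation}\label{const}
|\Re(\zeta(z)-\zeta(z'))|+\eta^{-1}|\Im(\zeta(z)-\zeta(z'))|\le\rho^{18}.
\end{equation}
Let $l$ be the first index for which $\prod_{k\le l}(1+c_0/\cos\phi_k)\ge\rho^{-19}$ along the trajectory of $z$. This product is at most $\rho^{-21}$, and $l\le1+19\log(1/\rho)/\log(1+c_0)$. If $m$ is large in terms of $\Omega$, both trajectories have more than $l$ collisions. Lemma \ref{comp} applies with $\delta\le N\rho^{22}$. Denote by $\Delta$ the difference between the two trajectories. Then
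$$
|\Delta t_k|+|\Delta\log\varkappa_k|\le N\rho^{21},\qquad k\le l .
$$

Put $J_k^*=\sum_{j\ge k}\omega_j^*$, $q_k=J^*_{k+1}/J_k^*$, and
$$
Y_k=(J_{k+1}^*)^{-1}\sum_{j>k}\omega_j^*\big(c(t_j)-c(t_k)\big)=X_k+i\eta I_k .
$$
Then $Y_0=\zeta(z)$. For $1\le k\le l$ we have $1/N\le X_k\le N$ and $|I_k|\le N$. By \eqref{rates},
$$
Y_{k-1}=c(t_k)-c(t_{k-1})+q_kY_k,\qquad q_k=\frac1{1+\tilde\varkappa_kX_k},\qquad\tilde\varkappa_k=\varkappa_k(1+O(\eta)).
$$
We use primes for the second trajectory. From the last formula,
$$
\Delta(q_kX_k)=q_kq_k'\big(\Delta X_k-X_kX_k'\Delta\tilde\varkappa_k\big),\qquad\Delta q_k=-q_kq_k'\,\Delta(\tilde\varkappa_kX_k).
$$
Note that $q_k'\tilde\varkappa_k\le N$ and that $\Im c$ is Lipschitz with constant $\eta$. It follows that
\begin{align*}
|\Delta X_{k-1}|&\le q_k|\Delta X_k|+N\rho^{21},\\
|\Delta I_{k-1}|&\le q_k\big(|\Delta I_k|+N|\Delta X_k|\big)+N\rho^{21}.
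\end{align*}
By Lemma \ref{lin} $(ii)$, $q_k\le(1+c_0/\cos\phi_k)^{-1}$. Iterating from $k=l$ down to $k=1$, we obtain $|\Delta X_0|+|\Delta I_0|\le Nl\rho^{19}+N\rho^{21}$. This proves \eqref{const}.

\textbf{Step 3: approximate invariance under rotations.}
Choose $r_0\in[\eta\rho^8/2,\eta\rho^8]$ such that $\rho^m/r_0$ is a power of two. Then
\begin{equation}\label{tele}
1-\sM_{\rho^m}=(1-M_{r_0})+\sum_rD_r ,
\end{equation}
where $r$ runs over the at most $NL$ dyadic multiples of $r_0$ up to $\rho^m$. Here $D_r=M_r-M_{2r}$ for $r<\rho^m$, and $D_r=M_r-\sM_r$ for $r=\rho^m$. Each $D=D_r$ is self-adjoint, commutes with $\iota$, and has two further properties.
\begin{enumerate}
\item[(D1)] $D$ is the integral of $T_pR_\beta$ against a signed measure of total mass zero and total variation at most two. The measure is supported where $|\Re p|\le Nr^2$ and $|\Im p|+|\beta|\le Nr$.
\item[(D2)] For $H\in L_2$ there is $H^\sharp$ with $\|H^\sharp\|\le N\|H\|$ such that $|T_pDH-DH|\le\rho H^\sharp$ whenever $|\Re p|\le\rho r^2$ and $|\Im p|\le\rho r$.
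\end{enumerate}
Property (D2) follows by differentiating the kernels of $M_r$ and $M_{2r}$.

Fix $r$, and put $\alpha_r=r\rho^{-8}$, so that $\eta/2\le\alpha_r\le\alpha_*$. Take smooth functions $\chi_j$ on $\bT^2\times\bS^1$ with $\sum_j\chi_j^2=1$ and $|\nabla\chi_j|\le N/\sigma$. Their supports have diameter at most $\sigma$, and the $\sigma$-neighborhoods $U_j$ of the supports have bounded overlap. Put
$$
G=1_{\cR_\rho}\,g\circ\Phi,\qquad G_j=\chi_jG .
$$
We ignore the indices with $G_j=0$. For the others, let $\zeta_j=\zeta(z_j)$ for some $z_j\in\cR_\rho\cap\operatorname{supp}\chi_j$. We claim that
\begin{equation}\label{inv}
\Big(\sum_j\|D(1-B^{\zeta_j}_{\alpha_r})G_j\|^2\Big)^{1/2}\le N\cE^w(g,t),
\end{equation}
where
$$
\cE^w(g,t)=\rho\|g\|+e^{-\lambda t}\|\partial_\theta g\|+\|1_{\Sigma\setminus\cR_{2\rho}}\,g\circ\Phi\| .
$$

By Minkowski's inequality, it suffices to prove \eqref{inv} with $R^{\zeta_j}_{-\alpha}$, $|\alpha|\le\alpha_r$, in place of $B_{\alpha_r}^{\zeta_j}$. Let $z\in\cR_\rho\cap\operatorname{supp}\chi_j$. Along $s\mapsto\Psi_sz$, the point $x+e^{i\theta}\zeta_j$ has the velocity $ie^{i\theta}(\zeta_j-\zeta(\Psi_sz))$. Therefore $\Psi_\alpha z$ is obtained from $z$ by the rotation about $\zeta_j$ through the angle $\alpha$, followed by the translation in the frame of the particle by
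$$
p=i\int_0^\alpha e^{i(s-\alpha)}\big(\zeta_j-\zeta(\Psi_sz)\big)\,ds .
$$
By \eqref{const},
$$
|p|\le\alpha_r\rho^{18}\le\rho r,\qquad|\Re p|\le\alpha_r(\eta+\alpha_r)\rho^{18}\le\rho r^2 .
$$
Let $\|H\|=1$ and $K=DH$. Then
\begin{align*}
\langle H,DR^{\zeta_j}_{-\alpha}G_j\rangle&=\int_{\cR_\rho}(R^{\zeta_j}_\alpha K)\,\chi_j\,(g\circ\Phi)\,d\mu\\
&\approx\int_{\cR_\rho}(K\circ\Psi_\alpha)\,\chi_j\,(g\circ\Phi)\,d\mu
\approx\int_{\cR_\rho}\big(K\chi_j\,(g\circ\Phi)\big)\circ\Psi_\alpha\,d\mu\\
&\approx\int_{\Psi_\alpha\cR_\rho}K\chi_j\,(g\circ\Phi)\,d\mu\approx\langle H,DG_j\rangle .
\end{align*}
The first approximation uses (D2). The second uses $|\chi_j\circ\Psi_\alpha-\chi_j|\le N\alpha_*/\sigma\le\rho$, and the third uses \eqref{jac}. For the fourth, note that by \eqref{slide} both $\cR_\rho$ and $\Psi_\alpha\cR_\rho$ contain $\cR_{2\rho}$. The total error is at most $N\|1_{U_j}e\|$, where
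$$
e=\rho|g\circ\Phi|+1_{\cR_\rho}|g\circ\Phi\circ\Psi_\alpha-g\circ\Phi|+1_{\Sigma\setminus\cR_{2\rho}}|g\circ\Phi| .
$$
We take the supremum over $H$, square, sum in $j$, and use \eqref{almost}. This proves \eqref{inv}.

\textbf{Step 4: one dyadic scale.}
Let $w'$ be a second small path. Define $\cR_\rho'$ with $w',t'$ in place of $w,t$, and put
$$
F=\iota\big(1_{\cR_\rho'}\,(\iota f)\circ\Phi^{w'}_{t'}\big),\qquad F_j=\chi_jF .
$$
Since $\iota R_\alpha^\zeta\iota=R_\alpha^{-\zeta}$, the estimate \eqref{inv} holds for $F_j$ with $\cE^{w'}(\iota f,t')$ on the right-hand side and with centers $\zeta_j'$ such that $-\zeta_j'$ satisfies \eqref{center}. Regular trajectories have $t_1>\rho^2$, so $\Re(\zeta_j-\zeta_j')\ge\rho^2$.

By (D1), $D$ moves points by at most $Nr\le\rho\sigma$. Therefore
$$
\langle F,DG\rangle=\sum_j\langle F_j,DG_j\rangle+O(\rho)\|f\|\|g\| .
$$
Writing $B=B_{\alpha_r}^{\zeta_j}$ and $B'=B_{\alpha_r}^{\zeta_j'}$, we have
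$$
\langle F_j,DG_j\rangle=\langle F_j,D(1-B)G_j\rangle+\langle D(1-B')F_j,BG_j\rangle+\langle F_j,B'DBG_j\rangle .
$$
By (D1) and Lemma \ref{rot}, $\|B'DB\|\le N\rho$. The Cauchy-Schwarz inequality and \eqref{inv} give
\begin{equation}\label{onescale}
|\langle F,DG\rangle|\le N\big(\cE^{w'}(\iota f,t')\|g\|+\|f\|\,\cE^w(g,t)\big).
\end{equation}

\textbf{Step 5: averaging and summation.}
Let $w$ and $w'$ be independent Brownian paths. By Jensen's inequality, $\bE\,\cE^w(g,t)\le\cE(g,t)$, and $P_tg$ differs from $\bE[G;\ w\text{ small}]$ by at most $N\cE(g,t)$ in $L_2$. The same holds for $P^*_{t'}f$ and $F$. Averaging \eqref{onescale} over the small paths gives
$$
|\langle P_{t'}^*f,D_rP_tg\rangle|\le N\big(\cE(\iota f,t')\|g\|+\|f\|\,\cE(g,t)\big).
$$
It remains to treat the first term in \eqref{tele}. We have $\|1_{\{d\le\rho^2\}}P^*_{t'}f\|\le\cE(\iota f,t')$. On $\{d>\rho^2\}$, Lemma \ref{basic} $(ii)$ with $s=\rho^2/4$ gives
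$$
(1-M_{r_0})P_tg=(1-M_{r_0})P_s^0P_{t-s}g .
$$
By Lemma \ref{free} $(ii)$, the right-hand side has norm at most $N\rho\|g\|$. Summing the terms of \eqref{tele} completes the proof. \qed

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}\label{sec7}

Put $A_1=A_0+1+1/\lambda$, $t_*=A_1L$, and $A=4A_1$. We first treat smooth data.

\begin{lemma}\label{smoothdata}
There is $\varepsilon_1=\varepsilon_1(\Omega)>0$ such that, for $bL\le t\le AL$,
$$
|\langle f,P_tg\rangle-\Pi f\,\Pi g|\le\nu^{\varepsilon_1}\|f\|_{\Lip}\|g\|_{\Lip}.
$$
\end{lemma}

\begin{proof}
We may assume that $\Pi f=0$ and $\|f\|_{\Lip}=\|g\|_{\Lip}=1$. Let $t'=bL/2$ and $\rho=\nu^\varepsilon$ with $\varepsilon$ small. By stationarity, the $\bP_\mu$-probability of meeting $\cS_{2\rho}$ during $[0,t]$ equals that of meeting it during $[A_0L,A_0L+t]$. By Proposition \ref{nonconc}, with $A+A_0$ in place of $A$, it is at most $NL^3\rho$. Hence $\cE(\iota f,t')+\cE(g,t-t')\le NL^{3/2}\rho^{1/2}$, and Proposition \ref{key} gives
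$$
\langle f,P_tg\rangle=\langle P^*_{t'}f,H\rangle+O(\rho^{1/3}),\qquad H=\sM_{\rho^m}P_{t-t'}g .
$$
By Lemma \ref{short} applied to $\iota f$, Theorem \ref{bdl}, and \eqref{smooth},
$$
|\langle P^*_{t'}f,H\rangle|\le N\nu^b+|\langle f,H\circ\Phi_{t'}\rangle|\le N\nu^b+N\nu^{\upsilon b/2}\rho^{-4m}.
$$
It remains to fix $\varepsilon$ sufficiently small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
\textbf{Step 1: reduction to smooth data.} Let $\rho=\nu^\varepsilon$ with a new small $\varepsilon$, and let $\sM=\sM_{\rho^m}$. We claim that
\begin{equation}\label{factor}
\Big\|P_{2t_*}-\int_0^1P_{t_*-s}\sM P_{t_*+s}\,ds\Big\|_{L_2\to L_2}\le\rho^{1/3}.
\end{equation}
Let $\|f\|=\|g\|=1$. By Lemma \ref{basic} $(iii)$, there is $s'\in[A_0L,A_0L+1]$ such that $g_1=P_{s'}g$ satisfies $\|\partial_\theta g_1\|\le\nu^{-1/2}$. Then $P_{t_*+s}g=P_tg_1$ with $t=t_*+s-s'$, and $e^{-\lambda t}\|\partial_\theta g_1\|\le\rho$.

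By Jensen's inequality and time reversal, the square of the last term in $\cE(g_1,t)$ is at most
$$
\int(\iota g)^2(z)\,\bP_z\big(Z\text{ meets }\cS_{2\rho}\text{ during }[s',t_*+1],\ \text{or }d(x(t_*+s))\le4\rho^2\big)\,d\mu(z).
$$
The first event has probability at most $NL^3\rho$ by Proposition \ref{nonconc}. Suppose that it does not occur and that $w$ is small. Then the trajectory visits $\{d\le4\rho^2\}$ a bounded number of times during $[t_*,t_*+1]$. Each visit lasts at most $4\rho$, because $|\dot d|>2\rho$ there. Thus
$$
\int_0^1\cE(g_1,t_*+s-s')^2\,ds\le NL^3\rho .
$$
We treat $P^*_{t_*-s}f=\iota P_{t_*-s}\iota f$ in the same way. Integrating the estimate of Proposition \ref{key} in $s$ gives \eqref{factor}.

\textbf{Step 2: the case $p=2$.} Let $\Pi f=0$ and $\|f\|=\|g\|=1$. Applying \eqref{factor} twice, we get
$$
\langle f,P_{4t_*}g\rangle=\int_0^1\!\!\int_0^1\big\langle\sM P^*_{t_*-s}f,\ P_{2t_*+s-s'}\,\sM P_{t_*+s'}g\big\rangle\,ds\,ds'+O(\rho^{1/3}).
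$$
The function $\sM1_\Sigma$ equals one on $\{d>N\rho^m\}$, so $|\Pi\sM P^*_{t_*-s}f|\le N\rho^{m/2}$. By Lemma \ref{smoothdata} and \eqref{smooth},
$$
|\langle f,P_{4t_*}g\rangle|\le N\rho^{1/3}+N\nu^{\varepsilon_1}\rho^{-8m}.
$$
For a suitable $\varepsilon$, this is at most $\nu^{\varepsilon_2}$ with $\varepsilon_2=\varepsilon_2(\Omega)>0$. Since $P_t-\Pi$ is a semigroup of contractions in $L_2$,
\begin{equation}\label{L2}
\|P_t-\Pi\|_{L_2\to L_2}\le\nu^{\varepsilon_2\lfloor t/(AL)\rfloor}\le e^{-\varepsilon_2t/(2A)},\qquad t\ge AL .
\end{equation}

\textbf{Step 3: general $p$.} Let $s=d_0/4$, and let $P'$ be as in Lemma \ref{free}. The heat kernel on $\bS^1$ at time $\nu s$ maps $L_2$ to $L_\infty$ with norm at most $N\nu^{-1/4}$. Denote by $g_k$ the Fourier coefficients of $g$ in $x$. Lemma \ref{free} $(i)$ gives
$$
\sup|(P')^3g|\le N\nu^{-2}\sum_k(1+|k|)^{-3/2}\|g_k\|_{L_2(\bS^1)}\le N\nu^{-2}\|g\| .
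$$
This holds first for continuous $g$. It shows that the kernel of $(P')^3$ has an $L_2$ density at every point, so it extends to bounded Borel $g$. Hence $|P_{3s}g|\le N\nu^{-2}\|g\|+3\nu\sup|g|$ on $\{d\ge d_0\}$.

Now let $\Pi g=0$ and $\sup|g|\le1$. By \eqref{exit}, the strong Markov property, and \eqref{L2},
$$
|P_tg|\le N\nu+N\nu^{-2}\|P_{t-N}g\|\le N\nu\quad\text{a.e.},\qquad t\ge A_*L,
$$
if $A_*\ge A$ is large. Thus $\|P_t-\Pi\|_{L_\infty\to L_\infty}\le\nu^{1/2}$ for all $t\ge A_*L$. Dividing $[0,t]$ into equal parts of length between $A_*L$ and $2A_*L$, we obtain $(i)$ for $p=\infty$ with $\beta=1/(4A_*)$. The case $p=1$ follows from $P_t^*=\iota P_t\iota$, and the remaining cases follow by interpolation.

Finally, apply Lemma \ref{short} to $g=\cos\theta$. Since $\Phi_t$ preserves $\mu$, this gives $(ii)$ for $p\le2$. The case $p>2$ follows by duality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
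Let $\|f\|_{\Lip}=\|g\|_{\Lip}=1$. For $t\le bL$, Lemma \ref{short} bounds the left-hand side of \eqref{stab} by $N\nu^b\le N\nu^{b/2}e^{-t/2}$. For $t\ge bL$, we use Lemma \ref{smoothdata}, \eqref{L2}, and Theorem \ref{bdl}. They show that both correlations are within $Ne^{-2\gamma t}\le N\nu^{\gamma b}e^{-\gamma t}$ of $\Pi f\,\Pi g$, for some $\gamma>0$. This proves \eqref{stab} for $\varsigma=1$, and \eqref{unif} follows from Theorem \ref{bdl}.

For $\varsigma<1$, approximate $f$ and $g$ uniformly within $Nh^\varsigma$ by functions of Lipschitz norm at most $N/h$. Taking $h=(\nu^\delta e^{-\gamma t})^{1/4}$ for \eqref{stab} and $h=e^{-\gamma t/4}$ for \eqref{unif} gives the assertion with smaller $\gamma$ and $\delta$.
\end{proof}

\appendix

\section{Proof of Lemma \ref{basic}}\label{appA}

$(i)$--$(ii)$ Consider the frames of both orientations modulo $\mathbb Z^2$, with the Haar measure. A frame is constant between collisions. The admissible set $\{u:u(c(t))\in\Omega\}$ has a moving $C^1$ boundary, and the flux through it is $|v\cdot n_x|\,dt\,dS_x\,d\theta$. The reflection preserves this flux. We can therefore argue as for the ordinary billiard flow. By the area formula, tangential collisions occur only for a null set of frames. The mean number of collisions up to time $t$ is bounded by the total flux, so collisions accumulate only for a null set. On the remaining frames, the evolution is invertible and preserves the measure. The orientation of $u_k$ is determined by that of $u_0$ and the parity of $k$, which gives $(i)$.

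Reversing the orientation of $u_0$ amounts to replacing $w$ with $-w$. The inverse evolution is the one driven by the reversed path. The law of a Brownian path is invariant under both operations, which gives the invariance of $\mu$ and the time reversal. The strong Markov property follows from that of $w$ and its symmetry. The last assertion in $(ii)$ holds because the speed is one.

$(iii)$ For the free semigroup,
$$
P^0_h(f^2)-(P_h^0f)^2=2\nu\int_0^hP^0_{h-s}\big(|\partial_\theta P^0_sf|^2\big)\,ds .
$$
The function $P_h(f^2)-(P_hf)^2$ is nonnegative and coincides with the left-hand side on $\{d>h\}$. Integrating it, and using the unit speed again, we get
$$
\|f\|^2-\|P_hf\|^2\ge2\nu\int_0^h\int_{\{d>2h\}}|\partial_\theta P_sf|^2\,d\mu\,ds .
$$
Take $f=P_{jh}g$, sum over $j\ge0$, and let $h\to0$. \qed

\section{Two estimates without scatterers}

We use van der Corput's lemma (see \cite[Chapter VIII]{St}). If $|\Xi''|\ge\Lambda$ on an interval, then the integral of $e^{i\Xi}\gamma$ over it is at most $N\Lambda^{-1/2}(\sup|\gamma|+\int|\gamma'|)$ in absolute value. All operators below preserve the Fourier modes $e^{ik\cdot x}u(\theta)$, $k\in2\pi\mathbb Z^2$. We denote by $\vartheta$ the angle from $k$ to $v$.

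\begin{lemma}\label{free}
Let $0<s\le1$.

$(i)$ We have $P_s^0=P'+P''$ with positive operators $P',P''$, where $P''$ has norm at most $\nu$ in every $L_p$ and in the supremum norm. The action $P_k'$ of $P'$ on the mode $k$ satisfies
$$
|P_k'u(\theta)|\le N\min\{1,(|k|\nu s^2)^{-1/2}\}\,\bE|u(\theta+w(s))| .
$$

$(ii)$ Let $\rho=\nu^\varepsilon$ and $s=\rho^2/4$. If $r\le\eta\rho^8$, then $\|(1-M_r)P_s^0\|_{L_2\to L_2}\le N\rho$.
\end{lemma}

\begin{proof}
On the mode $k$, the operator $P_s^0$ sends $u$ to $\bE[e^{i\Xi}u(\theta+w(s))]$, where $\Xi=|k|\int_0^s\cos(\vartheta+w)\,dt$. Write $w=\bar w+ah$ with $h(t)=\sin(\pi t/s)$. Here $a$ is a centered Gaussian variable of variance $4\nu s/\pi^2$ that is independent of $\bar w$, and $w(s)=\bar w(s)$. Let $P'$ be the contribution of the event $\{\sup|\bar w|\le\eta,\ |a|\le\eta\}$. Its complement has probability at most $\nu$.

Fix $\bar w$ and integrate in $a$. The supremum and the total variation of the density of $a$ are at most $N(\nu s)^{-1/2}$. If $|\sin\vartheta|\le1/2$, then $|\partial_a^2\Xi|\ge|k|s/N$, and the integral is at most $N(|k|\nu s^2)^{-1/2}$. If $|\sin\vartheta|\ge4\eta$, then $|\partial_a\Xi|\ge|k|s|\sin\vartheta|/N$, while the total variation of $\partial_a\Xi$ on $[-\eta,\eta]$ is at most $2|k|s\eta$. An integration by parts bounds the integral by
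\begin{equation}\label{ibp}
N\big(|k|\nu^{1/2}s^{3/2}|\sin\vartheta|\big)^{-1}.
\end{equation}
These two bounds and the trivial one prove $(i)$.

The operator $1-M_r$ multiplies the mode $k$ by a function bounded by $\min\{2,|k|r(r+|\sin\vartheta|)\}$. If $|\sin\vartheta|\ge4\eta$, its product with \eqref{ibp} is at most $Nr\nu^{-1/2}s^{-3/2}\le NL^2\rho^5$. Otherwise the function is at most $N(|k|r\eta)^{1/2}$, and its product with the bound in $(i)$ is at most $N(r\eta/\nu)^{1/2}s^{-1}\le NL^2\rho^2$. Plancherel's theorem gives $(ii)$.
\end{proof}

\begin{lemma}\label{rot}
Let $\eta\rho^8/2\le r\le\rho^{10}$ and $\alpha=r\rho^{-8}$. Suppose that
\begin{align*}
&|\zeta|+|\zeta'|\le N,\qquad|\Im\zeta|+|\Im\zeta'|\le N\eta,\qquad\Re(\zeta-\zeta')\ge\rho^2,\\
&|\Re p|\le Nr^2,\qquad|\Im p|+|\beta|\le Nr .
\end{align*}
Then $\|B_\alpha^{\zeta'}(T_pR_\beta-1)B^\zeta_\alpha\|_{L_2\to L_2}\le N\rho$.
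\end{lemma}

\begin{proof}
Put $Y=\zeta-\zeta'$ and $Y'=p+e^{i\beta}\zeta-\zeta'$. The operator in question equals
$$
T_{\zeta'}B_\alpha(T_{Y'}R_\beta-T_Y)B_\alpha T_{-\zeta}.
$$
We have $\Re(Y'-Y)=O(r^2+r\eta)$ and $\Im(Y'-Y)=O(r)$. Hence $|Y'|^2-|Y|^2=O(r^2+r\eta)$, and therefore
$$
|Y'|-|Y|=O(r^2\rho^{-10}),\qquad\arg Y'-\arg Y=O(r\rho^{-2}).
$$
Next, $T_Y=R_{\arg Y}T_{|Y|}R_{-\arg Y}$, and the same holds for $Y'$. The rotations $R_\gamma$ commute with $B_\alpha$, and $\|B_\alpha(R_\gamma-1)\|\le N|\gamma|/\alpha$. Up to an error $Nr\rho^{-2}/\alpha=N\rho^6$, it thus suffices to bound the norm of $B_\alpha(T_{|Y'|}-T_{|Y|})B_\alpha$.

On the mode $k$, the operator $T_y$ with $y>0$ is the multiplication by $e^{iy|k|\cos\vartheta}$. So this norm is at most $N|k|r^2\rho^{-10}$ on that mode. On the other hand, the kernel of $B_\alpha T_yB_\alpha$ is
$$
\alpha^{-2}\int\varphi\Big(\frac{\vartheta-\vartheta_1}\alpha\Big)\varphi\Big(\frac{\vartheta-\vartheta_2}\alpha\Big)e^{iy|k|\cos\vartheta}\,d\vartheta .
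$$
It vanishes unless $|\vartheta_1-\vartheta_2|\le2\alpha$. It is at most $N\alpha^{-2}(y|k|)^{-1/2}$, by van der Corput's lemma where $|\cos\vartheta|\ge1/2$ and by an integration by parts elsewhere. By Schur's test, the norm is therefore also at most $N(|k|\rho^2\alpha^2)^{-1/2}$. The smaller of the two bounds does not exceed
$$
N\big(|k|r^2\rho^{-10}\big)^{1/3}\big(|k|\rho^2\alpha^2\big)^{-1/3}=N\rho^{4/3},
$$
uniformly in $k$.
\end{proof}

\end{document}
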